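\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\e}{\bm{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\oR}{\overline{\mathcal{R}}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Mahler's classification of real numbers generated by primitive morphisms}
\author{Claude}
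\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an irrational number whose base-$b$ expansion is generated by a primitive morphism is an $S$-number, provided that the characteristic polynomial of the morphism is irreducible up to a power of the variable. If the incidence matrix is merely nonsingular, the same conclusion holds in all but finitely many bases. In Section~\ref{sec:2} we use Mahler's method in several variables, with exponents taken from a thin slab, to reduce the problem to a statement about the zeros of certain sequences. In Sections~\ref{sec:3} and \ref{sec:4} we prove that statement. Its main part is a Skolem--Mahler--Lech theorem for linear recurrences whose coefficients are rational functions of powers of $b$ with linearly recurrent exponents.
\end{abstract}

\section{Introduction and the main results}\label{sec:1}

It is usually much harder to find the class of a number in Mahler's classification than to prove its transcendence. For a real transcendental number $\xi$, let $w_d(\xi)$ be the supremum of the $w$ for which
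$$0<|P(\xi)|<H(P)^{-w}$$
has infinitely many solutions $P\in\Z[Y]$ of degree at most $d$, where $H(P)$ is the largest absolute value of the coefficients. One always has $w_d(\xi)\geq d$. The number $\xi$ is an \emph{$S$-number} if $w_d(\x%
i)=O(d)$, a \emph{$U$-number} if some $w_d(\xi)$ is infinite, and a \emph{$T$-number} otherwise (see \cite{Bug}). The Subspace Theorem, which is the main source of transcendence results on digit expansions, gives bounds for $w_d$ that grow too fast to separate $S$-numbers from $T$-numbers. Our aim is to make this separation for numbers generated by morphisms whose images have different lengths.

We begin with the earlier results related to Mahler functions of one variable. Galochkin~\cite{Gal} obtained measures linear in the degree for values of solutions of first order Mahler equations. Adamczewski and Cassaigne~\cite{AC} showed that no automatic number is a Liouville number, and Adamczewski and Bugeaud~\cite{AB11} that irrational automatic numbers are $S$- or $T$-numbers. These results were extended to more general Mahler values by Bell, Bugeaud, and Coons~\cite{BBC} and by Adamczewski and Faverjon~\cite{AF26}. The last paper also discusses Becker's conjecture that irrational automatic numbers are $S$-numbers.

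Automatic sequences come from uniform morphisms. Now let $\varphi$ be any morphism on the words over $\{1,\ldots,r\}$. Its incidence matrix is $S=(s_{ij})$, where $s_{ij}$ is the number of occurrences of $j$ in $\varphi(i)$. We assume that $\varphi$ is \emph{primitive}, that is, some power of $S$ has positive entries, and that $\varphi$ has a fixed point $u_0u_1u_2\cdots$ with $|\varphi(u_0)|\geq2$. Given an integer $b\geq2$ and a map $\kappa\colon\{1,\ldots,r\}\to\{0,\ldots,b-1\}$, we put
\begin{equation}\label{eq:xi}
\xi=\sum_{n=0}^\infty\kappa(u_n)b^{-n}.
\end{equation}
The digits of $\xi$ have linear block complexity. Hence $\xi$ is rational or transcendental by Adamczewski and Bugeaud~\cite{AB07}. The same authors~\cite{AB11} proved that an irrational number of linear complexity is an $S$-number, a $T$-number, or a Liouville number, with a bound for $w_d$ that exceeds every power of $d$. See Nguyen~\cite{Ngu} for recent results of this type. These methods leave open whether a number \eqref{eq:xi} can be a $T$-number.

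Cobham~\cite{Cob} observed that $\xi$ is a value of a Mahler function of $r$ variables. Two obstacles stand between this observation and a bound $w_d(\xi)=O(d)$.

The first is the number of variables. The usual auxiliary function of degree $d$ gains only a factor of order $d^{1/r}$ over Liouville's inequality, whereas a factor of order $d$ is needed. The second is that $\xi$ is one component of the solution of a system. An algebraic independence measure for all the components has an exponent that depends on their transcendence degree.

Our strategy is the following. In Subsection~\ref{sec:2.1} we let the exponents of the auxiliary function range over a slab which is thin in the Perron--Frobenius direction and wide in all the others. The width has no effect on heights, and this removes the first obstacle. For the second, we treat the entries of the iterated system as additional variables, as in the work of Adamczewski and Faverjon~\cite{AF}. In Subsection~\ref{sec:2.2} we show that an exceptionally good algebraic approximation to $\xi$ is a root of several consecutive specializations of the auxiliary polynomial. We then compare an irreducible factor with its transform, an idea familiar from multiplicity estimates for Mahler functions (see \cite{Nis}). This comparison requires a Skolem--Mahler--Lech property of the orbit, which we prove in Sections~\ref{sec:3} and \ref{sec:4}.

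\begin{mainthm}\label{thm:main}
Let $\varphi$ be primitive and suppose that the number $\xi$ in \eqref{eq:xi} is irrational. Assume one of the following conditions.
\begin{enumerate}
\item The characteristic polynomial of $S$ is $X^e\Psi(X)$, where $e\geq0$ and $\Psi$ is irreducible over $\Q$.
\item $\det S=\pm1$ and $b\geq3$.
\item $\varphi$ extends to an automorphism of the free group on $\{1,\ldots,r\}$.
\item $\det S\neq0$ and $b\geq b_0$, where $b_0$ is a constant depending only on $\varphi$.
\end{enumerate}
Then $\xi$ is an $S$-number.
\end{mainthm}

The theorem does not cover every primitive morphism in every base. If (i) fails, we have no result when $\det S=0$, and finitely many bases may be missing when $\det S\neq0$.

Suppose that all eigenvalues of $S$ other than the Perron--Frobenius eigenvalue $\lambda$ lie in the open unit disc. Then every monic irreducible factor of the characteristic polynomial that does not vanish at $\lambda$ is equal to $X$, so (i) holds.

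\begin{cor}
Every irrational number generated by a primitive morphism of Pisot type is an $S$-number, in every integer base.
\end{cor}

\begin{ex}
Let $u_0u_1\cdots$ be the fixed point of one of the morphisms
$$1\mapsto12,\quad2\mapsto13,\quad3\mapsto1\qquad\text{and}\qquad1\mapsto1222,\quad2\mapsto1.$$
The characteristic polynomials are $X^3-X^2-X-1$ and $X^2-X-3$. The first morphism generates the Tribonacci word, and the second is not of Pisot type. In both cases the letter $1$ has an irrational frequency. Therefore $\sum_{u_n=1}b^{-n}$ is an $S$-number for every $b\geq2$.
\end{ex}

We derive the Main Theorem from two separate results. Put $\ell_i(k)=|\varphi^k(i)|$. By the Perron--Frobenius theorem, $\lambda>1$ and
\begin{equation}\label{eq:PF}
\ell_i(k)/\lambda^k\longrightarrow\ell_i>0\qquad(k\to\infty).
\end{equation}
Writing $\varphi^k(i)=v_0v_1\cdots v_{\ell_i(k)-1}$, define
$$x_i(k)=b^{-\ell_i(k)},\qquad y_i(k)=\sum_{n<\ell_i(k)}\kappa(v_n)b^{-n}.$$
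Let $\cR$ be the $\Q$-algebra of sequences generated by $x_i$, $x_i^{-1}$, and $y_i$ $(1\leq i\leq r)$. We call a set of integers $k\geq0$ \emph{eventually periodic} if it is the union of a finite set and finitely many infinite arithmetic progressions. Consider the condition
\begin{enumerate}
\renewcommand{\labelenumi}{(Z)}
\item For every $u\in\cR$, the set $\{k\mid u(k)=0\}$ is eventually periodic.
\end{enumerate}
We denote by $M(\gamma)$ the Mahler measure of an algebraic number $\gamma$.

\begin{thm}\label{thm:approx}
Suppose that {\rm(Z)} holds. Then there is a constant $C$ such that, for every $D\geq1$, only finitely many algebraic numbers $\gamma$ of degree $D$ satisfy
\begin{equation}\label{eq:good}
|\xi-\gamma|\leq M(\gamma)^{-CD}.
\end{equation}
\end{thm}

\begin{thm}\label{thm:Z}
Each of the conditions {\rm(i)--(iv)} of Theorem~\ref{thm:main} implies {\rm(Z)}.
\end{thm}

Under the hypotheses of Theorem~\ref{thm:main}, $\xi$ is transcendental by \cite{AB07}. Theorems~\ref{thm:approx} and \ref{thm:Z} show that Koksma's exponents satisfy $w_d^\ast(\xi)\leq Cd$. Since $w_d(\xi)\leq w_d^\ast(\xi)+d-1$ (see \cite[Chapter~3]{Bug}), the Main Theorem follows.

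\begin{rem}
Our concern is the non-uniform case. The proofs also apply to uniform morphisms, primitive or not, for which $\ell_i(k)=\lambda^k$ and the argument for (i) involves only one variable.
\end{rem}

\section{Proof of Theorem \ref{thm:approx}}\label{sec:2}

\subsection{Preparation for the proof of Theorem \ref{thm:approx}}\label{sec:2.1}

For a word $v_0\cdots v_{n-1}$, write $\x^{[v_0\cdots v_{n-1}]}=x_{v_0}\cdots x_{v_{n-1}}$. Define
$$F_j(\x)=\sum_{u_n=j}\x^{[u_0\cdots u_{n-1}]},\qquad J_{ij}(\x)=\sum_{\varphi(i)=vjv'}\x^{[v]},$$
where the second sum runs over the occurrences of $j$ in $\varphi(i)$. Since $\varphi^{k+1}(i)=\varphi^k(\varphi(i))$, we have
\begin{equation}\label{eq:orbit}
x_i(k+1)=\prod_{j=1}^rx_j(k)^{s_{ij}},\qquad\y(k+1)=J(\x(k))\,\y(k).
\end{equation}
In particular $\cR$ is stable under the shift $k\mapsto k+1$. Since $u_0u_1\cdots$ is fixed by $\varphi^k$,
\begin{equation}\label{eq:value}
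\xi=\sum_{j=1}^ry_j(k)F_j(\x(k))\qquad(k\geq0).
\end{equation}

\begin{lem}\label{lem:generic}
Suppose that {\rm(Z)} holds. Then there is an infinite arithmetic progression $\cP$ such that every $u\in\cR$ with infinitely many zeros in $\cP$ vanishes at all large $k\in\cP$.
\end{lem}

\begin{proof}
For a progression $\cP$, let $I(\cP)$ be the ideal of those $u\in\cR$ which vanish at all large $k\in\cP$. As $\cR$ is Noetherian, we can choose $\cP$ so that $I(\cP)$ is maximal among these ideals. If $u$ has infinitely many zeros in $\cP$, then (Z) gives a progression $\cP'\subset\cP$ with $u\in I(\cP')$. Since $I(\cP')\supset I(\cP)$, the two ideals are equal.
\end{proof}

We fix such a progression $\cP$, with common difference $\pi$, and put $\oR=\cR/I(\cP)$. A nonzero element of $\oR$ has only finitely many zeros in $\cP$. Hence $\oR$ is a domain, and each element of its fraction field $\cK$ has a rational value at every large $k\in\cP$. The shift $k\mapsto k+\pi$ induces a field embedding $\theta\colon\cK\to\cK$. For $Q\in\cK[Y]$ and large $k\in\cP$, we write $Q_k\in\Q[Y]$ for the polynomial obtained by evaluating the coefficients at $k$.

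The next lemma will be used again in Section~\ref{sec:4}. The norm in it is the maximum norm.

\begin{lem}\label{lem:cover}
Let $\Lambda$ be an abelian group with homomorphisms $\ell\colon\Lambda\to\R$ and $\ell'\colon\Lambda\to\R^n$. For $L,W>0$, put
$$B(L,W)=\{\nu\in\Lambda\mid|\ell(\nu)|\leq L,\ \|\ell'(\nu)\|\leq W\}.$$
If $I$ is an interval of length $T>0$, then $\{\nu\in\Lambda\mid\ell(\nu)\in I,\ \|\ell'(\nu)\|\leq2W\}$ is covered by at most $4^n\lceil T/L\rceil$ translates of $B(L,W)$ by elements of $\Lambda$.
\end{lem}

\begin{proof}
Divide $I$ into $\lceil T/L\rceil$ intervals of length at most $L$, and $[-2W,2W]^n$ into $4^n$ cubes of side $W$. Two elements of $\Lambda$ mapped into the same cell differ by an element of $B(L,W)$.
\end{proof}

We denote by $\|P\|$ the sum of the absolute values of the coefficients of a polynomial $P$.

\begin{lem}\label{lem:aux}
There are positive constants $c_1,c_2,E_0$ with the following property. For every integer $E\geq E_0$ there are $L\geq1$ and a nonzero $Q\in\oR[Y]$ of degree at most $E$ such that, for all large $k\in\cP$, some nonzero rational multiple $P_k$ of $Q_k$ lies in $\Z[Y]$ and satisfies
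\begin{equation}\label{eq:aux}
\|P_k\|\leq b^{c_1L\lambda^k},\qquad|P_k(\xi)|\leq b^{-c_2EL\lambda^k}.
\end{equation}
\end{lem}

\begin{proof}
Let $\ell_-$ and $\ell_+$ be the least and the greatest of the $\ell_i$, and put $c=(4^r\ell_+)^{-1}$. We assume that $E\geq\max(3\cdot4^r,1/c)$. Choose an integer $n\geq1$ with $2^n>(nE+1)^r$, and put
$$L=nE,\qquad T=\lfloor cEL\rfloor\geq cEL/2.$$
We use the notation of Lemma~\ref{lem:cover} with $\Lambda=\Z^r$, $\ell(\nu)=\sum_i\nu_i\ell_i$, and $\ell'(\nu)=(\nu_2,\ldots,\nu_r)$. The set $B(L,T)$ is finite. For $e\geq0$, let $V(e)$ be the $\Q$-subspace of $\oR$ spanned by
$$\x^\nu\y^\mu\qquad(\nu\in B(L,T),\ \mu\in\Z_{\geq0}^r,\ \mu_1+\cdots+\mu_r\leq e).$$
We have $\dim V(nE)\leq(nE+1)^r\dim V(0)$ and $\dim V(0)\geq1$. Hence there is an $e\in\{0,E,\ldots,(n-1)E\}$ such that
\begin{equation}\label{eq:doubling}
\dim V(e+E)\leq2\dim V(e).
\end{equation}

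For $0\leq j\leq E$, expand $(\sum_iy_iF_i(\x))^j$ as a formal power series in $\x$. Keep the terms of total degree less than $T$ in $\x$, and let $\eta_j$ be the resulting element of $\oR$. Consider the $\Q$-linear map
\begin{equation}\label{eq:map}
V(e)^{E+1}\longrightarrow\oR,\qquad(q_0,\ldots,q_E)\longmapsto\sum_{j=0}^Eq_j\eta_j.
\end{equation}
Its image lies in the span of the $\x^\nu\y^\mu$ with
$$-L\leq\ell(\nu)\leq L+\ell_+T,\qquad\|\ell'(\nu)\|\leq2T,\qquad\mu_1+\cdots+\mu_r\leq e+E.$$
By Lemma~\ref{lem:cover}, this span is contained in a sum of at most $4^{r-1}(\ell_+T/L+3)$ spaces of the form $\x^{\nu_0}V(e+E)$. By \eqref{eq:doubling}, its dimension is at most
$$2\cdot4^{r-1}(\ell_+cE+3)\dim V(e)\leq E\dim V(e).$$
So \eqref{eq:map} has a nonzero element $(q_j)$ in its kernel. We may assume that each $q_j$ is an integral linear combination of the monomials spanning $V(e)$. Put $Q=\sum_jq_jY^j$.

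Now let $k\to\infty$ in $\cP$, all other parameters being fixed. By \eqref{eq:PF}, for large $k$ we have
$$\Bigl|\sum_i\nu_i\ell_i(k)\Bigr|\leq2L\lambda^k\quad(\nu\in B(L,T)),\qquad\ell_i(k)\leq2\ell_+\lambda^k.$$
Moreover $0\leq y_i(k)\leq b$, $b^{\ell_i(k)}y_i(k)\in\Z$, and $e\leq L$. Hence $q_j(k)=O(b^{2L\lambda^k})$, and
$$P_k=b^{\lceil(2+2\ell_+)L\lambda^k\rceil}Q_k$$
has integer coefficients. The first bound in \eqref{eq:aux} holds with $c_1=5+2\ell_+$.

In the $j$-th power of the right-hand side of \eqref{eq:value}, the terms of total degree $t$ in $\x$ contribute at most $b^j(t+1)^j\max_ix_i(k)^t$. Therefore
$$|\xi^j-\eta_j(k)|\leq b^{-\ell_-T\lambda^k/2}$$
for large $k$. Since $\sum_jq_j(k)\eta_j(k)=0$, we obtain
$$|P_k(\xi)|\leq b^{(c_1L-\ell_-T/2)\lambda^k}\leq b^{(c_1-c\ell_-E/4)L\lambda^k}.$$
This is the second bound, with $c_2=c\ell_-/8$, as soon as $E\geq c_1/c_2$.
\end{proof}

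\subsection{Proof of Theorem \ref{thm:approx}}\label{sec:2.2}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Choose an integer $c_3\geq\max(E_0,4c_1/c_2)$ and put
$$C=4c_2^{-1}(c_2c_3+c_1)\lambda^{(c_3+1)\pi}.$$
Suppose that, for some $D$, infinitely many $\gamma$ of degree $D$ satisfy \eqref{eq:good}. Their Mahler measures tend to infinity, so we may assume throughout that $M(\gamma)$ is large. Apply Lemma~\ref{lem:aux} with $E=c_3D$. To each $\gamma$ we attach the least $k\in\cP$ with $c_2L\lambda^k\geq4\log_bM(\gamma)$.

We claim that
\begin{equation}\label{eq:run}
Q_{k+i\pi}(\gamma)=0\qquad(0\leq i\leq c_3).
\end{equation}
Put $P=P_{k+i\pi}$ and $N=L\lambda^{k+i\pi}$. By the choice of $k$,
$$\tfrac14c_2N\lambda^{-(c_3+1)\pi}\leq\log_bM(\gamma)\leq\tfrac14c_2N.$$
Thus \eqref{eq:good} gives $|\xi-\gamma|\leq b^{-(c_2E+c_1)N}$, and by \eqref{eq:aux}
$$|P(\gamma)|\leq|P(\xi)|+E(|\xi|+1)^E\|P\|\,|\xi-\gamma|=O(b^{-c_2EN}).$$
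On the other hand, if $P(\gamma)\neq0$, Liouville's inequality gives
$$|P(\gamma)|\geq\|P\|^{1-D}M(\gamma)^{-E}\geq b^{-c_1DN-c_2EN/4}\geq b^{-c_2EN/2}.$$
These bounds are incompatible for large $N$, which proves \eqref{eq:run}.

Write $Q$ as an element of $\cK^\times$ times a product of monic irreducible polynomials in $\cK[Y]$. By \eqref{eq:run}, for each $i$ one of these factors $R$ satisfies $R_{k+i\pi}(\gamma)=0$. Since $R_{k+i\pi}$ is a monic polynomial over $\Q$, such a factor has degree at least $D$. But $\deg Q\leq c_3D$, so at most $c_3$ factors have degree at least $D$, while $i$ takes $c_3+1$ values. Consequently there are a factor $R$ and indices $i<i'$ such that
$$R_{k+i\pi}(\gamma)=R_{k+i'\pi}(\gamma)=0$$
for infinitely many $\gamma$.

Put $t=i'-i$. The resultant of $R$ and $\theta^t(R)$ is an element of $\cK$ with infinitely many zeros in $\cP$, so it is zero. As $R$ is irreducible, it divides $\theta^t(R)$. Both polynomials are monic of the same degree, whence $\theta^t(R)=R$. This means that $R_{k+t\pi}=R_k$ for all large $k\in\cP$. Thus there are only finitely many polynomials $R_k$, and they cannot have infinitely many roots $\gamma$. This contradiction proves the theorem.
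\end{proof}

\section{Proof of Theorem \ref{thm:Z}}\label{sec:3}

\subsection{Preparation for the proof of Theorem \ref{thm:Z}}\label{sec:3.1}

Conditions (ii)--(iv) are handled by the $p$-adic method of Bell, Ghioca, and Tucker. We recall the short argument.

\begin{lem}[cf.\ Bell, Ghioca, and Tucker \cite{BGT}]\label{lem:padic}
Let $\Phi$ be a polynomial self-map of $\Z_p^n$ with coefficients in $\Z_p$, and let $\bm a\in\Z_p^n$. Suppose that the Jacobian determinant of $\Phi$ is a unit at every point $\Phi^k(\bm a)$. Then, for every polynomial $G$ over $\Q_p$, the set $\{k\mid G(\Phi^k(\bm a))=0\}$ is eventually periodic.
\end{lem}

\begin{proof}
The orbit is eventually periodic modulo $p^2$. So some iterate of $\Phi$ maps a ball $\Phi^{k_0}(\bm a)+p^2\Z_p^n$ into itself. In the coordinate $\bm t$ of the point $\Phi^{k_0}(\bm a)+p^2\bm t$, this iterate is congruent modulo $p^2$ to an invertible affine map. Hence a further iterate $\Phi^h$ is congruent to the identity modulo $p^2$. By Poonen's interpolation theorem~\cite{Poo}, the sequence $j\mapsto\Phi^{k_0+jh}(\bm a)$ is given by power series converging on $\Z_p$. The same is then true of $j\mapsto G(\Phi^{k_0+i+jh}(\bm a))$ for $0\leq i<h$. By Strassmann's theorem, each of these functions is zero or has finitely many zeros.
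\end{proof}

Under condition (i) we know of no suitable prime, and we use a different result. Let $\lambda>1$ be a real algebraic integer which exceeds the absolute values of its other conjugates. Write $\Tr$ for the trace from $\Q(\lambda)$ to $\Q$, and put
$$\Gamma=\{\nu\in\Q(\lambda)\mid\Tr(\nu\lambda^k)\in\Z\text{ for all large }k\}.$$
This is a subgroup of $\R$ with $\Z\subset\Gamma$ and $\lambda\Gamma=\Gamma$. Let $\cO$ be the ring of finite sums $\sum_{\nu\in\Gamma}c_\nu z^\nu$ with $c_\nu\in\Q$, and let $\cF$ be its fraction field. The rule $\sigma(z^\nu)=z^{\lambda\nu}$ defines an automorphism of $\cF$. For $f=\sum c_\nu z^\nu\in\cO$ and large $k$, put
$$f[k]=\sum_\nu c_\nu b^{-\Tr(\nu\lambda^k)}\in\Q.$$
We have
\begin{equation}\label{eq:trace}
\Tr(\nu\lambda^k)=(\nu+o(1))\lambda^k\qquad(k\to\infty).
\end{equation}
So if $f\neq0$, the term with the least exponent dominates, and $f[k]\neq0$ for large $k$. Hence $f\mapsto(f[k])_k$ extends to an embedding of $\cF$ into the ring of germs at infinity of rational sequences, and $(\sigma f)[k]=f[k+1]$. We use the same notation for vectors and matrices over $\cF$.

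\begin{thm}\label{thm:SML}
Let $A\in\mathrm{GL}_m(\cF)$, and let $\e(k)\in\Q^m$ be column vectors with
$$\e(k+1)=A[k]\,\e(k)$$
for all large $k$. Then, for every row vector $g\in\cF^m$, the set of large $k$ with $g[k]\,\e(k)=0$ is eventually periodic.
\end{thm}

\noindent
We prove this theorem in Section~\ref{sec:4}. When $\lambda$ is an integer, it concerns a skew-linear map over a one-dimensional base, a situation studied by Ghioca and Xie~\cite{GX}. In general the base has dimension $[\Q(\lambda):\Q]$.

\subsection{Proof of Theorem \ref{thm:Z}}\label{sec:3.2}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Assume (i). Then $\Psi$ is the minimal polynomial of $\lambda$, and $\lambda$ dominates its other conjugates because $S$ is primitive. For large $k$, the sequence $\ell_i(k)$ satisfies the linear recurrence with characteristic polynomial $\Psi$. Therefore $\ell_i(k)=\Tr(\nu_i\lambda^k)$ for some $\nu_i\in\Gamma$, that is, $x_i(k)=z^{\nu_i}[k]$.

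Let $u\in\cR$. For some $n$, the germ of $u$ lies in the $\cF$-vector space $V$ spanned by the germs of the monomials in $y_1,\ldots,y_r$ of degree at most $n$. By \eqref{eq:orbit}, the shift maps $V$ into itself. The shift is injective on germs and is semilinear with respect to the automorphism $\sigma$, so it takes a basis of $V$ to a basis. Thus a basis of $V$, written as a column $\e(k)$, satisfies the hypothesis of Theorem~\ref{thm:SML}. Since $u(k)=g[k]\,\e(k)$ for some $g$, condition (Z) follows.

In the other cases we apply Lemma~\ref{lem:padic} to the map $\Phi$ that sends $(\x(k),\y(k))$ to $(\x(k+1),\y(k+1))$ according to \eqref{eq:orbit}. Its Jacobian determinant is a Laurent monomial in $\x$ times $\det S\cdot\det J(\x)$. So it suffices to find a prime $p\nmid b\det S$ such that $\det J(\x(k))$ is a $p$-adic unit for every $k$. Note that $J(1,\ldots,1)=S$.

Under (ii), take any prime $p$ dividing $b-1$. Then $J(\x(k))\equiv S\pmod p$.

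Under (iii), we have $\det S=\pm1$. The matrix $J$ is the abelianized Jacobian of $\varphi$ in the free differential calculus~\cite{Fox}. The chain rule shows that it is invertible over $\Z[x_1^{\pm1},\ldots,x_r^{\pm1}]$. So $\det J$ is a monomial up to sign, and any prime $p\nmid b$ will do.

Under (iv), fix a prime $q\nmid\det S$ and a primitive $q$-th root of unity $\zeta$. If $\bm\zeta$ is an $r$-tuple of powers of $\zeta$, then $\det J(\bm\zeta)\equiv\det S\pmod{1-\zeta}$, and so $\det J(\bm\zeta)\neq0$. The product $\Delta$ of these determinants over all such $r$-tuples is a nonzero rational integer divisible by $\det S$. By Siegel's theorem~\cite{Sie}, the greatest prime factor of $b^q-1$ tends to infinity with $b$. Hence for $b\geq b_0$ there is a prime $p\mid b^q-1$ with $p\nmid\Delta$. Modulo a prime of $\Z[\zeta]$ above $p$, the integer $b$ is congruent to a power of $\zeta$. So each $\x(k)$ is congruent to one of the tuples $\bm\zeta$, and $\det J(\x(k))$ is a $p$-adic unit.
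\end{proof}

\section{Proof of Theorem \ref{thm:SML}}\label{sec:4}

We keep the notation of Theorem~\ref{thm:SML}. The idea is that the linear relations satisfied by $\e(k)$ along an infinite set of indices are generated by relations of bounded size, independently of the set. Applying this to all translates of one set leads to a recurrence with constant coefficients. We need three lemmas.

For $f\in\cF^\times$, let $h(f)$ be the infimum of the $L\geq0$ such that $f=f_1/f_2$, where all exponents of $f_1,f_2\in\cO$ lie in $[0,L]$.

\begin{lem}\label{lem:height}
We have $h(ff'^{\,\pm1})\leq h(f)+h(f')$ and $h(\sigma f)=\lambda h(f)$. If $h(f)=0$, then $f\in\Q^\times$.
\end{lem}

\begin{proof}
The first two assertions are immediate. Let $v$ be the valuation of $\cF$ given on $\cO$ by the least exponent. If $f\notin\Q$, there is a $c\in\Q$ for which $v(f-c)$ is finite and nonzero. For $f=f_1/f_2$ as above we have $|v(f-c)|=|v(f_1-cf_2)-v(f_2)|\leq L$. Hence $h(f)>0$.
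\end{proof}

There is a constant $C>0$ such that, for all large $k$,
\begin{equation}\label{eq:size}
\e(k)=t_k\e'(k),\qquad t_k\in\Q^\times,\quad\e'(k)\in\Z^m,\quad\|\e'(k)\|\leq b^{C\lambda^k}.
\end{equation}
Indeed, clearing denominators and using \eqref{eq:trace}, we see that $A[k]$ is a nonzero rational multiple of an integer matrix with entries at most $b^{O(\lambda^k)}$ in absolute value. Multiplying these matrices and summing the geometric series in the exponent gives \eqref{eq:size}.

For an infinite set $Z$ of positive integers, put
$$N(Z)=\{g\in\cF^m\mid g[k]\,\e(k)=0\text{ for all large }k\in Z\}.$$
This is an $\cF$-subspace of $\cF^m$. By the \emph{exponents} of a vector in $\cO^m$ we mean the exponents occurring in its entries.

\begin{lem}\label{lem:gap}
Let $t\in\R$ and $g',g''\in\cO^m$. Suppose that all exponents of $g'$ are less than $t$ and all exponents of $g''$ are greater than $t+C$. If $g'+g''\in N(Z)$, then $g',g''\in N(Z)$.
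\end{lem}

\begin{proof}
We may assume that the coefficients of $g'$ and $g''$ are integers. Let $k\in Z$ be large. By \eqref{eq:trace} and \eqref{eq:size}, the number $g'[k]\,\e'(k)$ is an integer multiple of $b^{-j}$ for some integer $j\leq t\lambda^k$, while $|g''[k]\,\e'(k)|<b^{-t\lambda^k}$. The sum of these two numbers is zero, so both are zero.
\end{proof}

\begin{lem}\label{lem:short}
There is a constant $L_0$, independent of $Z$, such that $N(Z)$ has a basis of vectors in $\cO^m$ whose exponents lie in $[0,L_0]$.
\end{lem}

\begin{proof}
Let $d=[\Q(\lambda):\Q]$ and $K=4^{d-1}m$. Fix an integer $a>2C$, and put $L_1=C+Ka$ and $L_0=4L_1$. Suppose that $g\in N(Z)\cap\cO^m$ has exponents in $[0,L]$, where $L>L_0$. We show that $g$ is an $\cF$-linear combination of elements of $N(Z)\cap\cO^m$ with exponents in $[0,3L/4]$. The lemma then follows by iteration, since every nonzero element of $N(Z)$ has a nonzero multiple in $\cO^m$ with nonnegative exponents.

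Let $\Lambda\subset\Gamma$ be the group generated by $1$ and the exponents of $g$. For $\nu\in\Lambda$ put $\ell(\nu)=\nu$, and let $\ell'(\nu)\in\Q^{d-1}$ consist of the coordinates of $\nu$ on $\lambda,\ldots,\lambda^{d-1}$ in the basis $1,\lambda,\ldots,\lambda^{d-1}$. Choose $W>0$ with $\|\ell'(\nu)\|\leq W$ for all exponents $\nu$ of $g$. The set $B=B(C,W)$ of Lemma~\ref{lem:cover} is finite and nonempty, and its translates $B+ia$ $(0\leq i\leq K)$ are disjoint.

We look for a nonzero $f\in\cO$, with exponents in the union of these translates, such that $fg$ has no exponent in $[L/2,L/2+C]$. There are $(K+1)\#B$ unknown coefficients. Every possible exponent $\nu$ of $fg$ satisfies $\|\ell'(\nu)\|\leq2W$, because $\ell'(a)=0$. So by Lemma~\ref{lem:cover} there are at most $4^{d-1}m\,\#B=K\#B$ linear conditions, and such an $f$ exists.

Now $fg=g'+g''$, where $g'$ has exponents in $[-C,L/2)$ and $g''$ has exponents in $(L/2+C,L+L_1]$. By Lemma~\ref{lem:gap}, both vectors lie in $N(Z)$. Both intervals have length at most $L/2+L_1\leq3L/4$. Multiplying $g'$ and $g''$ by monomials, we move their exponents into $[0,3L/4]$.
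\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SML}]
Let $Z$ be the set of large $k$ with $g[k]\,\e(k)=0$. We may assume that $Z$ is infinite and $g\neq0$. Let $g_1,\ldots,g_n$ be a basis of $N(Z)$. Since $g\in N(Z)$, we have $n\geq1$, and for all large $k$
\begin{equation}\label{eq:Z}
k\in Z\iff g_1[k]\,\e(k)=\cdots=g_n[k]\,\e(k)=0.
\end{equation}
Define a semilinear bijection $\tau$ of $\cF^m$ by $\tau(g')=\sigma(g')A$. Then
$$\tau(g')[k]\,\e(k)=g'[k+1]\,\e(k+1),$$
so that $\tau^jN(Z)=N(Z-j)$, where $Z-j=\{k>0\mid k+j\in Z\}$. We also write $\tau$ for the induced map on $\bigwedge^n\cF^m$, and we put $\omega=g_1\wedge\cdots\wedge g_n$. By Lemma~\ref{lem:short}, for every $j\geq0$ we have
\begin{equation}\label{eq:bounded}
\tau^j\omega=\psi_j\omega_j,
\end{equation}
where $\psi_j\in\cF^\times$ and the coordinates of $\omega_j$ are elements of $\cO$ with exponents in $[0,nL_0]$.

Let $s\geq1$ be minimal such that $\omega,\tau\omega,\ldots,\tau^s\omega$ are linearly dependent over $\cF$. Write the relation as
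\begin{equation}\label{eq:relation}
\tau^s\omega+\sum_{i\in I}a_i\tau^i\omega=0,\qquad a_i\in\cF^\times,\quad I\subset\{0,\ldots,s-1\}.
\end{equation}
As $\tau$ is bijective, the minimality of $s$ shows that $0\in I$.

First we determine the shape of the $a_i$. Applying $\tau^j$ to \eqref{eq:relation} and using \eqref{eq:bounded}, we get
$$\omega_{s+j}+\sum_{i\in I}\rho_{ij}\,\omega_{i+j}=0,\qquad\rho_{ij}=\sigma^j(a_i)\,\psi_{i+j}/\psi_{s+j}.$$
The vectors $\omega_j,\ldots,\omega_{j+s-1}$ are linearly independent. By Cramer's rule,
\begin{equation}\label{eq:rho}
h(\rho_{ij})\leq snL_0\qquad(i\in I,\ j\geq0).
\end{equation}
Let $\delta$ be the greatest common divisor of the numbers $s-i$ $(i\in I)$, and put
$$p_i(X)=\frac{X^s-X^i}{X^\delta-1}=X^i+X^{i+\delta}+\cdots+X^{s-\delta}\qquad(i\in I).$$
By the Euclidean algorithm, the $p_i$ generate the unit ideal of $\Z[X^{\pm1}]$. We regard $\cF^\times$ as a $\Z[X^{\pm1}]$-module, with $X$ acting by $\sigma$, and write the action exponentially.

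For $i,i'\in I$, consider $f=a_i^{p_{i'}}/a_{i'}^{p_i}$. In the product $\sigma^j(f)$, substitute $\sigma^t(a_i)=\rho_{it}\psi_{s+t}/\psi_{i+t}$, and likewise for $a_{i'}$. All the factors $\psi_t$ cancel, because
$$(X^s-X^i)p_{i'}-(X^s-X^{i'})p_i=0.$$
What remains is a product of at most $2s$ of the $\rho$'s and their inverses. By \eqref{eq:rho} and Lemma~\ref{lem:height}, $\lambda^jh(f)\leq2s^2nL_0$ for every $j\geq0$. Hence $f\in\Q^\times$.

Choose $q_i\in\Z[X^{\pm1}]$ with $\sum_{i\in I}q_ip_i=1$, and put $\phi=\prod_{i\in I}a_i^{q_i}$. Modulo $\Q^\times$ we have
$$\phi^{p_i}=\prod_{i'\in I}a_{i'}^{p_iq_{i'}}\equiv\prod_{i'\in I}a_i^{p_{i'}q_{i'}}=a_i.$$
Therefore
\begin{equation}\label{eq:shape}
a_i=c_i\phi^{p_i},\qquad c_i\in\Q^\times\quad(i\in I).
\end{equation}

Next we pass to a recurrence with constant coefficients. Fix $k_0$ so large that, for all $k\geq k_0$, the elements of $\cF$ used below can be evaluated at $k$, the matrix $A[k]$ is invertible, $\phi[k]\neq0$, the vectors $g_i[k]$ are linearly independent, and both \eqref{eq:Z} and the recurrence for $\e(k)$ hold. Put $A_k=A[k-1]\cdots A[k_0]$, so that $\e(k)=A_k\e(k_0)$, and define
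$$\Omega(k)=(g_1[k]A_k)\wedge\cdots\wedge(g_n[k]A_k)\in{\textstyle\bigwedge^n}\Q^m.$$
Evaluating \eqref{eq:relation} at $k$ and applying $\bigwedge^nA_k$, we obtain
$$\Omega(k+s)+\sum_{i\in I}a_i[k]\,\Omega(k+i)=0.$$
Define $\Pi(k)\in\Q^\times$ by $\Pi(k)=1$ for $k_0\leq k<k_0+\delta$ and $\Pi(k+\delta)=\phi[k]\Pi(k)$. By \eqref{eq:shape}, $a_i[k]=c_i\Pi(k+s)/\Pi(k+i)$. So the sequence $\Omega^\ast(k)=\Omega(k)/\Pi(k)$ satisfies
$$\Omega^\ast(k+s)+\sum_{i\in I}c_i\,\Omega^\ast(k+i)=0\qquad(k\geq k_0).$$

Finally, let $\iota\colon\bigwedge^n\Q^m\to\bigwedge^{n-1}\Q^m$ be the contraction with $\e(k_0)$. For linearly independent row vectors $v_1,\ldots,v_n$, we have $\iota(v_1\wedge\cdots\wedge v_n)=0$ if and only if $v_i\,\e(k_0)=0$ for every $i$. By \eqref{eq:Z}, an integer $k\geq k_0$ therefore belongs to $Z$ if and only if $\iota\,\Omega^\ast(k)=0$. Each coordinate of $\iota\,\Omega^\ast(k)$ satisfies a linear recurrence with constant rational coefficients. Its set of zeros is eventually periodic by the classical Skolem--Mahler--Lech theorem~\cite{Lech}. Hence $Z$ is eventually periodic.
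\end{proof}

\end{document}
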